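\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\title{Triple bubbles for immiscible fluids in $\mathbb R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\Ha}{\mathcal H}

\begin{document}

\maketitle

We prove that standard triple bubbles of immiscible fluids minimize surface energy in $\R^n$ and $\Sn$, for all $n\ge2$ and any six surface tensions satisfying the strict triangle inequalities. This solves the three-bubble problem in $\R^n$ for all volumes unless one of the enclosed fluids wets the junction of the others. In that case we solve it for the volumes at which a standard triple bubble exists, and in $\R^3$ one bubble of every minimizer is then a solid torus.

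The new tool is a family of \emph{virtual clusters}, which do not fit into any space but obey the same identities and inequalities as actual ones.

\section{Introduction}

The double bubble theorem is due to Hutchings, Morgan, Ritor\'e and Ros \cite{hmrr} in $\R^3$ and to Reichardt \cite{re} in $\R^n$. Lawlor \cite{la} extended it to immiscible fluids, for which each interface has its own cost per unit area. Whatever the costs, two bubbles do best with three spherical caps.

With equal costs, the triple bubble problem was solved in the plane by Wichiramala \cite{wi} and in higher dimensions by Milman and Neeman \cite{mn}. Very recently Wang \cite{wa1,wa2}, Lu, Wang, Xia and Zhang \cite{lwxz}, and Xu \cite{xu} settled Sullivan's conjecture for up to $n+1$ bubbles, again with equal costs.

Three bubbles with unequal costs can behave quite differently. As observed in \cite{to}, the familiar triple bubble can be in equilibrium only if the six costs are the edge lengths of a tetrahedron. That paper exhibits, for other costs, a cluster containing a torus bubble. We know of no earlier proof that such a cluster is a minimizer.

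A \emph{cluster} $\Omega$ will be a partition of $\R^n$ or $\Sn$ into four fluids $\Omega_0,\dots,\Omega_3$ of positive volume and finite perimeter, taken up to null sets. In $\R^n$ exactly one of them, the exterior, has infinite volume; it may carry any label. The energy is
$$E(\Omega)=\sum_{i<j}\sigma_{ij}\,\Ha^{n-1}(\Sigma_{ij}),\qquad \Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j .$$
Throughout, $n\ge2$ and the tensions $\sigma_{ij}=\sigma_{ji}$ satisfy the strict triangle inequalities. Let $\theta^i_{jk}$ be the angle opposite $\sigma_{jk}$ in the plane triangle with sides $\sigma_{ij},\sigma_{ik},\sigma_{jk}$. We say that fluid $i$ \emph{wets} if
$$\theta^i_{jk}+\theta^i_{kl}+\theta^i_{lj}>2\pi .$$
For example, fluid $0$ wets if $\sigma_{01}=\sigma_{02}=\sigma_{03}=1$ and the other tensions lie between $\sqrt3$ and $2$. Standard triple bubbles (Definition \ref{std}) are explicit clusters bounded by pieces of spheres.

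\vskip 0.1in
\noindent{\bf Theorem 9.1.} \emph{In $\R^n$ and in $\Sn$:}
\begin{enumerate}
\item \emph{Every standard triple bubble has least energy among clusters with the same volumes.}
\item \emph{Standard triple bubbles exist for all volumes if no fluid wets. In $\R^n$ they also exist for all volumes if the exterior wets.}
\item \emph{Suppose that some fluid wets, or that the tensions are the edge lengths of a nondegenerate tetrahedron. Then every minimizer having the volumes of a standard triple bubble is standard.}
\end{enumerate}
\vskip 0.1in

In a standard triple bubble an enclosed wetting fluid fills a region homeomorphic to a disk times $\mathbb S^{n-2}$. So a bubble of a minimizer can be a solid torus in $\R^3$, and can be disconnected in $\R^2$. When the exterior wets, the three bubbles of a minimizer form a ring around a tunnel in $\R^3$, and around an empty chamber in $\R^2$. Compare the questions of Almgren and Heppes for soap bubbles \cite[Problems 1 and 5]{sm}.

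One range is left unsolved. A wetting fluid of small enough volume belongs to no standard triple bubble. Where no standard triple bubble exists we do not identify the minimizers.

\section{Acknowledgments}

We owe the general plan to \cite{wa2}, \cite{lwxz} and \cite{xu}: concavity in a Gram matrix gives an inequality for first moments, which feeds a maximum principle on the M\"obius orbit of a competitor. For tetrahedral tensions their argument needs little change. The removal of fluxes by rotations in Section 7 is an idea of \cite{wa2}, and the use of $\R^{2n}$ in Section 8 comes from \cite{lwxz}. The Voronoi description of bubbles is from \cite{mn}. Short inclusion--exclusion formulas for actual unions of balls go back to \cite{nw} and \cite{ed}.

For wetting tensions that plan breaks down, because M\"obius images of a competitor can have volumes that no standard triple bubble has. Our main contribution is the construction of virtual clusters for those volumes, and the proof of concavity for them.

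\section{Voronoi clusters}

We work on the unit sphere $\Sn\subset\R^{n+1}$ and write $|A|$ for the volume of $A\subset\Sn$. For symmetric matrices we write $G[\lambda]=\lambda^TG\lambda$ and $W\cdot G=\operatorname{tr}(WG)$.

\begin{defn}
A \emph{configuration} is a list of affine functions $f_i(x)=c_i\cdot x-\kappa_i$ on $\R^{n+1}$, indexed by some of the labels $0,1,2,3$, including $0$. We require that $f_0=0$, that the $c_i$ be distinct, and that no three of them be collinear. Let $K_i$ be the part of the closed unit ball where $f_i$ is largest, and let $\Omega_i=K_i\cap\Sn$. For an edge $e=ij$ put
$$f_e=f_i-f_j,\quad c_e=c_i-c_j,\quad \kappa_e=\kappa_i-\kappa_j,\quad \ell_e=|c_e|,\quad w_e=\Ha^n(K_i\cap K_j)/\ell_e .$$
Put also
$$V_i=|\Omega_i|,\qquad M_i=\int_{\Omega_i}x,\qquad \Psi=\int_{\Sn}\max_i f_i .$$
In matrix formulas the indices run over $1,2,3$. Let $G=(c_i\cdot c_j)$, and define $W$ by $W[\xi]=\sum_{i<j}w_{ij}(\xi_i-\xi_j)^2$, summed over all edges with $\xi_0=0$. Thus $W\cdot G=\sum w_e\ell_e^2$.

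If all four $V_i$ are positive we call $\Omega$ a \emph{Voronoi cluster}, and we call $s_e=(\ell_e^2-\kappa_e^2)^{1/2}$ its \emph{own tensions}.
\end{defn}

The quantities $V$, $W$ and $\Psi$ are continuous functions of $(G,\kappa)$. For a Voronoi cluster $W$ is positive definite, since the ball is connected. M\"obius maps act on the vectors $(c_i,\kappa_i)$ by Lorentz transformations. They therefore preserve Voronoi clusters, the matrix $G-\kappa\kappa^T$, and the $s_e$.

\begin{lem}\label{ids}
Every configuration satisfies
\begin{equation}\label{euler}
\Psi+\kappa\cdot V=\sum c_i\cdot M_i=W\cdot G .
\end{equation}
The energy of a Voronoi cluster for its own tensions is $n\,W\cdot G$. Where $G$ is positive definite,
\begin{gather}
d\Psi=\tfrac12\,W\cdot dG-V\cdot d\kappa,\label{dpsi}\\
dV=-nW\,d\kappa\quad\text{when $G-\kappa\kappa^T$ is held fixed.}\label{dv}
\end{gather}
\end{lem}
\begin{proof}
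The divergence theorem on $K_i$ gives $M_i=\sum_jw_{ij}c_{ij}$, and hence \eqref{euler}. Since $d\Psi=\sum M_i\cdot dc_i-V\cdot d\kappa$, it also gives \eqref{dpsi}. On $\Sigma_e$ the spherical gradient of $f_e$ is normal and has length $s_e$. So the energy is $-\sum\int_{\Omega_i}\Delta f_i=n\sum c_i\cdot M_i$.

Finally, move the configuration by the conformal field $u-(u\cdot x)x$, whose divergence is $-n\,u\cdot x$. Then $\dot c_i=\kappa_iu$ and $\dot\kappa_i=c_i\cdot u$, while $\dot V_i=-n\,u\cdot M_i=-n(W\dot\kappa)_i$. Every $\dot\kappa$ arises in this way when $G$ is positive definite.
\end{proof}

Fix positive volumes $V$. Let $h_V(G)$ be the largest value of $\sum c_i\cdot M_i(\Omega')$ over measurable partitions $\Omega'$ of $\Sn$ with these volumes. A Voronoi cluster with volumes $V$ is the unique maximizer for its own $c_i$, because it maximizes $\sum\int_{\Omega'_i}f_i$ pointwise. We quote the following from \cite[Theorem 3.1, Lemma 3.2, Proposition 3.3 and (3.12)]{xu}; see also \cite{wa2} and \cite{lwxz}.

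\begin{thm}\label{gram}
The function $h_V$ is continuous and concave on positive semidefinite $3\times3$ matrices. For positive definite $G$ there is a unique $\kappa$ giving a Voronoi cluster with volumes $V$. Near such $G$ the function $h_V$ is $C^2$, and along any line of matrices
$$\dot h_V=\tfrac12\,W\cdot\dot G,\qquad \ddot h_V\le-\sum w_e\dot\ell_e^{\,2}.$$
\end{thm}

\begin{cor}\label{tangent}
Let $G$ and $W$ belong to a Voronoi cluster. For any partition $\Omega'$ with the same volumes, and any vectors $c_1',c_2',c_3'$ with Gram matrix $G'$,
\begin{equation}\label{tan}
2\sum c_i'\cdot M_i(\Omega')\le W\cdot(G+G').
\end{equation}
\end{cor}
\begin{proof}
For positive definite $G$ this says that $h_V$ lies below its tangent plane. Otherwise perturb the $c_i$ to make them independent, alter $\Omega'$ on a small set to match the new volumes, and pass to the limit.
\end{proof}

\section{Virtual clusters}

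We now let $G$ have a negative eigenvalue. In this section $G$ is any symmetric $3\times3$ matrix whose $2\times2$ principal submatrices are positive definite. Define $d_{ij}\in(0,\pi)$ by $\cos d_{ij}=G_{ij}/\sqrt{G_{ii}G_{jj}}$. We call $G$ \emph{overfull} if $d_{12}+d_{13}+d_{23}\ge2\pi$.

\begin{lem}\label{signs}
The nonzero $\lambda$ with $G[\lambda]\le0$, if there are any, lie in a single pair of opposite open orthants. There is such a $\lambda$ with positive entries exactly when $G$ is overfull. An overfull $G$ is positive semidefinite exactly when the angles sum to $2\pi$.
\end{lem}
\begin{proof}
Since $G$ has at least two positive eigenvalues, these $\lambda$ form two opposite connected sets, and they avoid the coordinate planes.

Hold the diagonal and $d_{12},d_{13}$ fixed. Then $G$ is positive definite exactly when
$$|d_{12}-d_{13}|<d_{23}<\min(d_{12}+d_{13},\,2\pi-d_{12}-d_{13}).$$
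At an endpoint lying in $(0,\pi)$ we have the Gram matrix of three plane vectors with a linear relation $\lambda$. Here $\lambda_2\lambda_3<0$ at the lower endpoint and $\lambda_2\lambda_3>0$ at the upper one. So in both cases $G[\lambda]<0$ beyond the endpoint. The entries of $\lambda$ have one sign exactly when the endpoint is $2\pi-d_{12}-d_{13}$.
\end{proof}

For any $\kappa\in\R^3$, the data $(G,\kappa)$ determine, up to an orthogonal map, a configuration for each set of labels $0ij$ or $0i$. These need not fit together into a configuration with four labels.

\begin{defn}\label{virt}
The \emph{virtual cluster} with data $(G,\kappa)$ is the collection of quantities
$$X=X^{012}+X^{013}+X^{023}-X^{01}-X^{02}-X^{03}+X^{0},$$
where $X$ is any of $V_i$, $w_e$, $W$ and $\Psi$. A superscript names the configuration in which $X$ is measured, and quantities involving an absent label are zero.
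\end{defn}

By linearity, virtual clusters satisfy $\Psi+\kappa\cdot V=W\cdot G$, \eqref{dpsi} and \eqref{dv}, whether or not $G$ is positive definite. Write $H_i$ for the cap $\{f_i>0\}\subset\Sn$. With $\{i,j,k\}=\{1,2,3\}$,
\begin{equation}\label{vols}
\begin{aligned}
V_0&=|\Sn|-\sum|H_i|+\sum_{i<j}|H_i\cap H_j|,\\
V_i&=|H_i|-|H_i\cap\{f_j>f_i\}|-|H_i\cap\{f_k>f_i\}| .
\end{aligned}
\end{equation}
Suppose the data come from an actual configuration, and that no point of the ball has $f_1,f_2,f_3\ge0$. Then, by pointwise inclusion and exclusion, the virtual quantities equal the actual ones.

The next lemma is what makes virtual clusters usable. The quantities attached to any one of the fluids $1,2,3$ are those of an actual configuration.

\begin{lem}\label{open}
Let $G$ be overfull and let all four virtual volumes be positive.
\begin{enumerate}
\item For each $i\in\{1,2,3\}$, the configurations $0ij$ and $0ik$ can be placed together so that $\sum\lambda_lf_l$ is a negative constant, with all $\lambda_l>0$, and so that fluid $0$ has volume at least $V_0$. In particular, $\{f_j\ge0\}$ and $\{f_k\ge0\}$ cut disjoint half-spaces from the hyperplane $\{f_i=0\}$.
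\item For any distinct labels $p,q$ we have $V_p\le|\{f_p>f_q\}|$. Hence $|\kappa_e|<\ell_e$ for every edge.
\item All $w_e$ are nonnegative. If $H_i\subset H_j$, then $\overline H_i\cap\overline H_k$ is empty and $ij$ is the only edge at $i$ with positive weight. If $H_i$ lies in neither of the other caps, then $w_{0i}>0$. The matrix $W$ is positive definite.
\end{enumerate}
\end{lem}
\begin{proof}
Place $c_j$ and $c_k$ on opposite sides of $c_i$ in a plane. The angle between them becomes $2\pi-d_{ij}-d_{ik}\le d_{jk}$. All three gaps are less than $\pi$, so $\sum\lambda_lc_l=0$ for some positive $\lambda$, and $\sum\lambda_lf_l$ is constant.

Bringing the centers of two caps closer does not decrease their intersection. So in this placement \eqref{vols} gives
$$0<V_0\le|\Sn\setminus(H_1\cup H_2\cup H_3)|-|H_1\cap H_2\cap H_3| .$$
Thus $f_1,f_2,f_3$ are all negative somewhere, and the constant is negative. This proves (1). Part (2) follows from (1) for $p=0$, and from \eqref{vols} otherwise.

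By (1), the numbers $V_i,w_{0i},w_{ij},w_{ik}$ are the actual ones for this placement, and the three closed caps have no common point. This gives the first two statements of (3). If $w_{0i}=0$, the connected sphere $\partial H_i$ is covered by its two disjoint closed intersections with $\overline H_j$ and $\overline H_k$. So it lies in one of these caps, say $\overline H_j$. Since $\overline H_i\cup\overline H_j\neq\Sn$, we get $H_i\subset H_j$.

The three caps are distinct, so every label is joined by a positive edge either to $0$ or to a label with a larger cap. The positive edges therefore connect all four labels.
\end{proof}

\section{Outline of the weighted triple bubble proof}

We build a concave function $J$ of the volumes on $\Sn$, equal to the energy of the standard triple bubble when there is one. For wetting tensions, virtual clusters supply its values at the remaining volumes.

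We then show that virtual clusters satisfy \eqref{tan}. We move $G$ along a line toward $G'$, keeping the volumes fixed. Until $G$ becomes positive semidefinite, each interface is a zone of a sphere, and concavity reduces to an inequality in one variable. From then on Corollary \ref{tangent} applies.

Inequality \eqref{tan} makes $E-J$, suitably normalized, superharmonic on the M\"obius orbit of any competitor. A study of the boundary values shows that it is nonnegative. The theorem in $\R^n$ follows by letting the curvature tend to zero.

\section{Triple bubbles in $\Sn$ and $\R^n$}

Let $\Gamma_{ij}=\frac12(\sigma_{0i}^2+\sigma_{0j}^2-\sigma_{ij}^2)$, with $\sigma_{ii}=0$. A Voronoi cluster has own tensions $\sigma$ exactly when $G=\Gamma+\kappa\kappa^T$. We call $\sigma$ \emph{tetrahedral} if $\Gamma$ is positive definite, and \emph{planar} if $\Gamma$ is positive semidefinite and singular. These are the cases in which $\sigma$ consists of the distances between four points of $\R^3$. Both terms include the strict triangle inequalities.

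Putting $\lambda_0=-\lambda_1-\lambda_2-\lambda_3$, we have
$$\Gamma[\lambda]=-\sum_{0\le i<j\le3}\lambda_i\lambda_j\sigma_{ij}^2,$$
which treats the four labels alike. Suppose $\Gamma$ has a negative eigenvalue. By Lemma \ref{signs}, the signs of its negative vectors split the labels in a fixed way, either one against three or two against two. The first happens exactly when the lone fluid wets. So at most one fluid wets, and we always give it the label $0$.

\begin{defn}\label{std}
A Voronoi cluster with own tensions $s$ is a \emph{standard triple bubble} in $\Sn$ if either
\begin{enumerate}
\item some fluid wets and $s=\sigma$; or
\item no fluid wets, $s$ is tetrahedral or planar, and $s_e\le\sigma_e$ for all $e$, with equality whenever $\Sigma_e$ has positive area.
\end{enumerate}
A standard triple bubble in $\R^n$ is the image of one of these under stereographic projection from an interior point of the exterior fluid, followed by a similarity.
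\end{defn}

M\"obius maps preserve this class. Any three of the functions $f_i$, taken alone, define a M\"obius image of a partition by three half great spheres. In particular they tie along an $(n-2)$-sphere.

\begin{prop}\label{torus}
Suppose fluid $0$ wets. The standard triple bubbles in $\Sn$ form a single nonempty M\"obius orbit. They have all six interfaces, their virtual and actual quantities agree, and $\Omega_0$ is homeomorphic to a triangle times $\mathbb S^{n-2}$.
\end{prop}
\begin{proof}
The matrix $\Gamma$ has signature $(2,1)$. So it is the Lorentz Gram matrix of three vectors $(c_i,\kappa_i)$, which are unique up to a Lorentz transformation. Take $\lambda>0$ with $\Gamma[\lambda]<0$. Then $g=\sum\lambda_if_i$ has no zero in the closed ball. If $g>0$, fluid $0$ is absent. The choices with $g<0$ form one M\"obius orbit, and for them no point of the ball has $f_1,f_2,f_3\ge0$.

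In this orbit we may take the $c_i$ in the $(x_1,x_2)$-plane. The lines $f_i=0$ and $f_j=0$ cross inside the unit disk, and $f_k<0$ at the crossing. So the interfaces $0i$, $0j$ and $ij$ all occur, and $\Omega_0$ is the part of $\Sn$ lying over a triangle contained in the open disk.
\end{proof}

No point lies on all three of the fluids $1,2,3$, so a divergent sequence of M\"obius maps makes $\min(V_1,V_2,V_3)$ tend to zero. Positive lower bounds on these three volumes therefore bound $V_0$ from below. This is why standard triple bubbles cannot realize all volumes.

Let $\mathcal V$ be the open simplex of positive volumes summing to $|\Sn|$.

\begin{prop}\label{profile}
Let $\sigma$ be tetrahedral or wetting. For $\kappa\in\R^3$ put $G=\Gamma+\kappa\kappa^T$, and use actual quantities in the first case and virtual ones in the second. There is an open set of $\kappa$, containing those of all standard triple bubbles with $s=\sigma$, that $V$ maps $C^1$-diffeomorphically onto $\mathcal V$. On it, either $G$ is positive semidefinite and the data are those of a standard triple bubble, or $G$ is overfull. The function $J(V)=n\,W\cdot G$ is positive and $C^2$, and
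\begin{equation}\label{hess}
\nabla J=(n-1)\kappa,\qquad \nabla^2J=-\frac{n-1}{n}\,W^{-1}<0 .
\end{equation}
If $V_0$ is close enough to $|\Sn|$, then $G$ is positive definite.
\end{prop}
\begin{proof}
Let $\mathcal U$ be the set of $\kappa$ for which all four volumes are positive. It is open and nonempty.

Consider $\kappa\in\mathcal U$ in the wetting case. If $G$ is positive semidefinite, then $g>0$ in the preceding proof would make the caps cover $\Sn$, giving $V_0=-|H_1\cap H_2\cap H_3|\le0$. So $g<0$ and we have a standard triple bubble. If $G$ is not positive definite, some $\lambda\ne0$ has $\Gamma[\lambda]\le G[\lambda]\le0$. By Lemma \ref{signs} its entries have one sign, and $G$ is overfull.

Thus in all cases, using Lemma \ref{open} where needed, $W$ is positive definite on $\mathcal U$ and $V_p\le|\{f_p>f_q\}|$. The last quantity tends to zero as $\kappa_p-\kappa_q\to+\infty$. So $V:\mathcal U\to\mathcal V$ is proper, and by \eqref{dv} it is a local diffeomorphism. It is therefore a covering map, and each component of $\mathcal U$ is mapped diffeomorphically onto $\mathcal V$.

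In the wetting case we take the component containing the standard triple bubbles. Their $\kappa$ form a connected set by Proposition \ref{torus}, since reflections do not change $\kappa$. In the tetrahedral case $W\ge0$ on all of $\R^3$. Integrating \eqref{dv} along a segment then shows that $V$ is injective on $\mathcal U$, so there is only one component.

Since $J=n(\Psi+\kappa\cdot V)$, equations \eqref{dpsi} and \eqref{dv} give
$$dJ=n\,\kappa^TW\,d\kappa+n\,\kappa\cdot dV=(n-1)\,\kappa\cdot dV,$$
and \eqref{hess} follows. The last statement needs proof only in the wetting case. There the caps meet in pairs and satisfy $|H_i|\le|\Sn|-V_0$. If they are small, so are the $d_{ij}$, and $G$ is not overfull.
\end{proof}

\begin{lem}\label{planar}
For planar $s$ and $V\in\mathcal V$ there is exactly one $\kappa$ giving a Voronoi cluster with own tensions $s$ and volumes $V$. It depends continuously on $s$ among planar and tetrahedral tensions.
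\end{lem}
\begin{proof}
At fixed $V$, the inequalities $V_p\le|\{f_p>f_q\}|$ bound $\kappa$ locally uniformly in $s$. Existence follows by approximation with tetrahedral tensions. For planar $s$, equation \eqref{dv} holds off a plane in $\R^3$, and hence everywhere by continuity. So uniqueness follows as above. Uniqueness and boundedness give continuity.
\end{proof}

\begin{prop}\label{exist}
Part (2) of Theorem \ref{main} holds.
\end{prop}
\begin{proof}
On the sphere it remains to treat a split of two against two, say $01$ against $23$. Here $\lambda_2\lambda_3>0$, so $\sigma_{23}$ lies beyond the upper endpoint in the proof of Lemma \ref{signs}. The plane figure at that endpoint has an affine relation with the same signs. It is therefore a strictly convex quadrilateral, with sides $\sigma_{02},\sigma_{21},\sigma_{13},\sigma_{30}$ and diagonals $s_{01}=\sigma_{01}$ and $s_{23}<\sigma_{23}$.

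Flex the quadrilateral, keeping its sides, so that $s_{01}$ decreases and $s_{23}$ increases, until $s_{23}=\sigma_{23}$. It stays strictly convex. Indeed, the angles at $0$ and $1$ increase but remain less than $\pi$, by the strict triangle inequalities. The other two angles decrease, and could vanish only if the whole figure became collinear.

We obtain an interval of planar tensions $s\le\sigma$. By Lemma \ref{planar} each has a Voronoi cluster with the given volumes, varying continuously. None has both interfaces $01$ and $23$. For if $\lambda$ is the affine relation of the quadrilateral, then $\sum\lambda_if_i$ has Lorentz length zero and cannot change sign on $\Sn$, whereas it would have opposite signs on those two interfaces.

If interface $23$ is absent at the start, or interface $01$ is absent at the end, that cluster is standard. Otherwise the two interfaces occur on disjoint nonempty open subsets of the interval. At some point neither occurs, and that cluster is standard.

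Now prescribe bubble volumes $v_i$ in $\R^n$, and let $p$ be the exterior label. For small $\varepsilon$ there is a standard triple bubble in $\Sn$ with volumes $\varepsilon^nv_i$; when the exterior wets, this is the last statement of Proposition \ref{profile}. Each cap $\{f_i>f_p\}$ contains bubble $i$ and lies in the union of the bubbles, so its radius is comparable to $\varepsilon$. These caps meet in pairs.

After a suitable stereographic projection and a dilation by $1/\varepsilon$, the caps become balls $B(y_i,r_i)$ with $y_i$, $r_i$ and $1/r_i$ bounded. Up to a common positive factor, $f_i-f_p$ becomes $s_{ip}(r_i^2-|y-y_i|^2)/(2r_i)$. Pass to a convergent subsequence. The limit has volumes $v_i$. Any interface present in the limit is present for small $\varepsilon$, so the limit is standard.
\end{proof}

\section{Moments and virtual clusters}

We begin with an inequality in one variable. For $R>0$ let $p(y)$ be a positive multiple of $(R^2-y^2)_+^{(n-1)/2}$, and let $m(y)=-p'(y)/y$.

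\begin{lem}\label{zone}
Suppose $y_1+y_2>0$ and $a=\int_{-y_2}^{y_1}m>0$. Put $p_1=p(y_1)$ and $p_2=p(y_2)$. Then for all real $\vartheta_1,\vartheta_2$,
$$\frac{(p_1\vartheta_1+p_2\vartheta_2)^2}{a}+y_1p_1\vartheta_1^2+y_2p_2\vartheta_2^2\ge0 .$$
\end{lem}
\begin{proof}
This is clear unless one of the $y_i$ is negative, say $y_2=-u$ with $0<u<\min(y_1,R)$. Since $-(p/y)'=m+p/y^2\ge m$, we have $a+p_1/y_1\le p_2/u$. By the Cauchy--Schwarz inequality,
$$(p_2\vartheta_2)^2\le\Bigl(a+\frac{p_1}{y_1}\Bigr)\Bigl(\frac{(p_1\vartheta_1+p_2\vartheta_2)^2}{a}+y_1p_1\vartheta_1^2\Bigr).$$
Multiply by $u/p_2$.
\end{proof}

\begin{prop}\label{concave}
Let $G$ be overfull and let the virtual volumes be positive. Then the virtual $\Psi$ is $C^2$ near $(G,\kappa)$, and $\partial_\kappa^2\Psi$ is positive definite. In any direction $(\dot G,\dot\kappa)$ with $\dot V=0$, the second derivative of $\Psi$ is nonpositive.
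\end{prop}
\begin{proof}
Each of the configurations $0ij$ and $0i$ has independent $c$'s, and has positive volumes by Lemma \ref{open} and \eqref{vols}. Give $\Sigma_e$ the measure $d\mu_e=d\Ha^{n-1}/s_e$. Differentiating across the moving interfaces, as in \cite[Lemma 3.2]{xu}, shows that the $\Psi$ of each configuration is $C^2$. Along a line in $(G,\kappa)$,
\begin{equation}\label{second}
\dot V_i=\sum_j\int_{\Sigma_{ij}}\dot f_{ij}\,d\mu_{ij},\qquad
\ddot\Psi=\sum_e\Bigl(\int_{\Sigma_e}\dot f_e^{\,2}\,d\mu_e-w_e|\dot c_e|^2\Bigr).
\end{equation}
Here we used $\sum\ddot c_i\cdot M_i=\sum w_e\,\ddot c_e\cdot c_e=-\sum w_e|\dot c_e|^2$, which holds because each $\ell_e^2$ is affine along the line. We call $\int\dot f_e\,d\mu_e$ the \emph{flux} through $e$.

In a configuration $0i$ we let $c_i$ move along its own line. In a configuration $0ij$ we let $c_i$ and $c_j$ move in their own plane. This leaves us free to add an infinitesimal rotation of that plane, independently in each of the three configurations.

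\smallskip
\noindent\emph{The contribution of one edge.} In a configuration $0ij$, write $\dot c_e=\dot\ell_e\,c_e/\ell_e+\vartheta\omega$, where $\omega$ is a unit vector of the plane perpendicular to $c_e$. Put $y=\omega\cdot x$, and orient $\omega$ so that the interface is the part $y<y_*$ of the sphere $\{f_e=0\}\cap\Sn$. On that sphere
$$\dot f_e=b+\vartheta y,\qquad b=\dot\ell_e\kappa_e/\ell_e-\dot\kappa_e .$$
The number $b$ is the same in every configuration containing $e$.

Let $p(y)$ be the $(n-1)$-volume of the slice at height $y$ of the disk spanning this sphere, divided by $\ell_e$. It has the form in Lemma \ref{zone}. The weight $w_e$ is the integral of $p$ over $y<y_*$, and the distribution of $y$ under $\mu_e$ has density $m$. Integration by parts gives
$$\int_{y<y_*}y\,m=-p(y_*),\qquad \int_{y<y_*}(y^2m-p)=-y_*\,p(y_*).$$

Now combine the configurations as in Definition \ref{virt}. An edge $0i$ occurs in two configurations with three labels, with cuts $y_1,y_2$ and coefficients $\vartheta_1,\vartheta_2$, and the whole sphere is subtracted once. By Lemma \ref{open}(1), $y_1+y_2>0$, so its virtual measure is $a=\int_{-y_2}^{y_1}m$. An edge $ij$ has one cut, and we give it a second with $y_2$ large, so that $p_2=0$. In both cases the virtual flux is
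$$ab-(p_1\vartheta_1+p_2\vartheta_2),$$
and the contribution to $\ddot\Psi$ is
\begin{equation}\label{edge}
ab^2-2b(p_1\vartheta_1+p_2\vartheta_2)-y_1p_1\vartheta_1^2-y_2p_2\vartheta_2^2-w_e\dot\ell_e^{\,2}.
\end{equation}
If $a=0$, then $w_e=p_1=p_2=0$ and both expressions vanish. If $a>0$ and the flux vanishes, then \eqref{edge} is nonpositive by Lemma \ref{zone}.

When $\dot G=0$ we may take all $\vartheta$ to be zero, which gives $\ddot\Psi=\sum a_e\dot\kappa_e^2$. This is positive definite by Lemma \ref{open}(3).

\smallskip
\noindent\emph{Removing the fluxes.} Suppose $\dot V=0$, and consider an edge $ij$ with $i,j\neq0$. If $\partial H_i$ and $\partial H_j$ cross, then $p_1>0$ for this edge. Rotating the configuration $0ij$ changes $\vartheta_1$ by any desired amount, and we use this to make the flux through $ij$ zero.

If they do not cross, the caps are disjoint or nested, since their closures do not cover $\Sn$. Disjoint caps give $a_{ij}=0$. If $H_i\subset H_j$, then $ij$ is the only edge at $i$ with $a>0$, so its flux is $\dot V_i=0$.

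Thus the fluxes through $12$, $13$ and $23$ vanish. The flux through $i0$ then equals $\dot V_i=0$. So every term \eqref{edge} is nonpositive.
\end{proof}

\begin{prop}\label{moment}
Let $\sigma$ be tetrahedral or wetting. Let $\Omega$ be a partition of $\Sn$ with volumes $V\in\mathcal V$ and moments $M_i$, and let $G$ and $W$ be given by Proposition \ref{profile}. Then
\begin{equation}\label{mom}
\sum_{i,j=1}^3(W^{-1})_{ij}\,M_i\cdot M_j\le J(V)/n .
\end{equation}
If equality holds and $G$ is positive definite, then $\Omega$ is standard, with $s=\sigma$.
\end{prop}
\begin{proof}
We first prove \eqref{tan} for these $G$ and $W$. If $G$ is positive semidefinite, this is Corollary \ref{tangent}. Otherwise $G$ is overfull. By continuity we may assume that $G'$ is positive definite. Let $G(t)=(1-t)G+tG'$, and let $t_1\in(0,1)$ be the first time at which $G(t)$ is positive semidefinite. For $t\le t_1$ some $\lambda\ne0$ has $G(t)[\lambda]\le0$, and hence $G[\lambda]\le0$. So $G(t)$ is overfull by Lemma \ref{signs}.

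By Proposition \ref{concave} and the implicit function theorem, we can continue $\kappa$ to a $C^1$ path $\kappa(t)$ along which the virtual volumes remain $V$. It is bounded by Lemma \ref{open}(2), so it continues up to $t_1$. Put $h(t)=\Psi(G(t),\kappa(t))+\kappa(t)\cdot V$. Then
$$h(t)=W(t)\cdot G(t),\qquad h'(t)=\tfrac12\,W(t)\cdot(G'-G).$$
Since $\partial_\kappa\Psi=-V$ is constant along the path, $h''$ is the second derivative of $\Psi$ in the direction $(\dot G,\dot\kappa)$. So $h$ is concave on $[0,t_1]$.

At $t_1$ the data are actual, and by Lemma \ref{open}(1) the virtual and actual quantities agree. Corollary \ref{tangent} at $t_1$, followed by concavity, gives
$$\sum c_i'\cdot M_i\le h(t_1)+(1-t_1)h'(t_1)\le h(0)+h'(0)=\tfrac12\,W\cdot(G+G').$$
This is \eqref{tan}.

Now choose $c_i'=\sum_j(W^{-1})_{ij}M_j$. Both $\sum c_i'\cdot M_i$ and $W\cdot G'$ equal the left side of \eqref{mom}, and \eqref{mom} follows.

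Suppose equality holds and $G$ is positive definite. Then $h_V$ meets its tangent plane at $G$ again at $G'$, so it is affine on the segment between them. All six $w_e$ are positive, by Proposition \ref{torus} or, in the tetrahedral case, because the cluster is a M\"obius image of the one with $\kappa=0$. Theorem \ref{gram} therefore forces $G'=G$. So $\Omega$ is the unique maximizer for the vectors $c_i'$, which is a standard triple bubble.
\end{proof}

\section{Comparison along the M\"obius orbit}

In this section $\sigma$ is tetrahedral or wetting. For any standard triple bubble $S$ with $s=\sigma$, concavity gives
\begin{equation}\label{plane}
J(V)\le E(S)+(n-1)\sum_{l=0}^3\kappa_l(S)\,\bigl(V_l-V_l(S)\bigr).
\end{equation}
Adding a constant to all four $\kappa_l$ does not change the right side.

\begin{lem}\label{bdry}
There is a constant $C$ such that $J(V(\Omega))\le C\,E(\Omega)$ for all clusters in $\Sn$. Along any sequence of clusters whose volumes converge to a vector with exactly two nonzero entries, $\limsup J/E\le1$.
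\end{lem}
\begin{proof}
Let fluid $i$ be the largest, and put $v=|\Sn|-V_i$. Apply to a fixed $S$ a conformal dilation by $\Lambda\ge1$ about an interior point of its fluid $i$. The image has energy $O(\Lambda^{1-n})$, its other fluids have volume $O(\Lambda^{-n})$, and $\kappa_l-\kappa_i=O(\Lambda)$. With $\Lambda^n=|\Sn|/v$, inequality \eqref{plane} gives $J\le Cv^{(n-1)/n}$. The isoperimetric inequality gives $E\ge cv^{(n-1)/n}$.

Next suppose the volumes tend to $V^*$, whose nonzero entries are $V_i^*$ and $V_j^*$. Let $A$ be the perimeter of a cap of volume $V_i^*$. The function equal to $\sigma_{il}$ on $\Omega_l$ has total variation at most $E$. Its sublevel sets at heights between $0$ and $\sigma_{ij}$ contain $\Omega_i$ and miss $\Omega_j$. So the coarea formula and the isoperimetric inequality give $\liminf E\ge\sigma_{ij}A$.

Choose $S$ so that its cap $\{f_i>f_j\}$ has volume $V_i^*$. Apply conformal dilations preserving this cap, about an interior point of the interface $ij$. As $\Lambda\to\infty$ the energy tends to $\sigma_{ij}A$ and the volumes tend to $V^*$. The difference $\kappa_i-\kappa_j$ is constant. For the other two labels $\kappa_l-\kappa_j$ becomes positive, because the caps $\{f_l>f_j\}$ shrink. In \eqref{plane} take $\kappa_j=0$, let $V\to V^*$, and then let $\Lambda\to\infty$. We obtain $\limsup J\le\sigma_{ij}A$.
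\end{proof}

Fix a cluster $\Omega$ in $\Sn$ and stereographic coordinates $y\in\R^n$. For $z=(x,t)\in\R^n\times\R^n$ with $\tau=|t|>0$, the metric
$$\Bigl(\frac{2\tau}{|y-x|^2+\tau^2}\Bigr)^2|dy|^2$$
is that of a unit sphere. Let $V(z)$ and $E(z)$ be the volumes and energy of $\Omega$ in this metric. They are the volumes and energy of a M\"obius image of $\Omega$. Put
$$P(z)=\tau^{1-n}E(z),\qquad U(z)=\tau^{1-n}J(V(z)).$$

\begin{prop}\label{compare}
We have $U\le P$. In particular, $E(\Omega)\ge J(V(\Omega))$. If $P-U$ tends to zero along some bounded sequence of points $z$, then $\Omega$ is standard, with $s=\sigma$.
\end{prop}
\begin{proof}
Let $\mu=\sum\sigma_{ij}\Ha^{n-1}|_{\Sigma_{ij}}$, computed in the Euclidean metric of $\R^n\times\{0\}$. Then
$$P(z)=2^{n-1}\int|z-y|^{2-2n}\,d\mu(y)$$
is a Newtonian potential in $\R^{2n}$, harmonic off $Z=\{t=0\}$.

As a function of $(x,\tau)$, each $V_i$ is a Poisson integral, and so is harmonic on hyperbolic space $\mathbb H^{n+1}$. In a suitable orthonormal frame its gradient is $nM_i$, where $M_i$ is the moment of the corresponding M\"obius image. By \eqref{hess} and \eqref{mom},
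\begin{equation}\label{sub}
\begin{aligned}
\tau^{n+1}\Delta_{\R^{2n}}U&=(\Delta_{\mathbb H^{n+1}}+n-1)\,J(V)\\
&=(n-1)\Bigl(J-n\sum(W^{-1})_{ij}\,M_i\cdot M_j\Bigr)\ge0 .
\end{aligned}
\end{equation}

So $u=(U-P)_+$ is subharmonic off $Z$, and $u\le CP$ by Lemma \ref{bdry}. Since $n\ge2$, the closed set $Z$ is polar. Hence the nonnegative superharmonic function $CP-u$ extends superharmonically to $\R^{2n}$ \cite[Theorem 5.2.1]{ag}. It follows that $\Delta u$ is a Radon measure whose negative part $\nu$ is at most a constant times $\mu$.

We claim that $\nu=0$. If not, the structure theory of sets of finite perimeter and the differentiation of measures \cite{ma} give a point $y$ of some $\Sigma_{ij}$ with the following properties. As $r\to0$, both $\mu(B_r(y))/r^{n-1}$ and $\nu(B_r(y))/r^{n-1}$ have finite positive limits, while the positive part of $\Delta u$ has mass $o(r^{n-1})$ in $B_r(y)$.

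Put $u_r(z)=r^{n-1}u(y+rz)$, and define $P_r$ likewise. For a smooth $\zeta\ge0$ supported in $B_1$ and equal to $1$ on $B_{1/2}$, these properties give
$$\limsup_{r\to0}\int u_r\,\Delta\zeta<0 .$$
On the other hand, the density bound on $\mu$ keeps $P_r$ bounded in $L^q(B_1)$ for $1<q<n/(n-1)$. Since $\Omega$ blows up at $y$ to two half-spaces, for each $z\notin Z$ the volumes $V(y+rz)$ tend to those of two complementary caps. By Lemma \ref{bdry}, $u_r/P_r\to0$ boundedly off $Z$. Hence $u_r\to0$ in $L^1(B_1)$, a contradiction.

Thus $u$ is subharmonic on $\R^{2n}$. It is nonnegative and at most $CP$, whose means over large spheres tend to zero. So $u=0$.

Now $P-U$ is nonnegative and superharmonic off $Z$, so it too extends across $Z$. If it tends to zero along a bounded sequence, the extension vanishes somewhere by lower semicontinuity. By the minimum principle it vanishes everywhere. Then \eqref{sub} gives equality in \eqref{mom} for every M\"obius image of $\Omega$. By dilating about a density point of $\Omega_0$, we find an image with $V_0$ as close to $|\Sn|$ as we like. Propositions \ref{profile} and \ref{moment} show that this image is standard, and hence so is $\Omega$.
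\end{proof}

\section{The main theorem}

\begin{thm}\label{main}
In $\R^n$ and in $\Sn$:
\begin{enumerate}
\item Every standard triple bubble has least energy among clusters with the same volumes.
\item Standard triple bubbles exist for all volumes if no fluid wets. In $\R^n$ they also exist for all volumes if the exterior wets.
\item Suppose that some fluid wets, or that the tensions are the edge lengths of a nondegenerate tetrahedron. Then every minimizer having the volumes of a standard triple bubble is standard.
\end{enumerate}
\end{thm}

\begin{proof}
Part (2) is Proposition \ref{exist}. For (1), let $S$ be standard with own tensions $s$. Replacing $\sigma$ by $s$ leaves the energy of $S$ unchanged and does not raise that of any competitor. So we may assume that $\sigma=s$ is tetrahedral, wetting or planar.

On the sphere, the first two cases follow from Proposition \ref{compare}, because $E(S)=J(V(S))$. In the planar case define $J(V)$ as the energy of the cluster in Lemma \ref{planar}. By that lemma, $J$ is a pointwise limit of the functions $J$ for tetrahedral tensions. So it is concave, and $E\ge J$ for all clusters. This proves (1) on the sphere. Part (3) on the sphere is the last statement of Proposition \ref{compare}.

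Now let $S$ and $\Omega$ be clusters in $\R^n$ with the same bubble volumes $v$. Regard them as clusters in $\Sn$, and use an inversion to put the point at infinity at $y=0$, so that the Euclidean metric is $4|y|^{-4}|dy|^2$. The metrics $4(|y|^2+\tau^2)^{-2}|dy|^2$ increase to it as $\tau\to0$. So along $z=(0,t)\to0$, for either cluster, $P$ tends to the Euclidean energy and the three bubble volumes $\tau^{-n}V_i(z)$ tend to $v_i$.

Regard $J$ as a function of the three bubble volumes, and put $J_\tau(v)=\tau^{1-n}J(\tau^nv)$. These functions are concave and nonnegative. Comparison with three disjoint caps bounds them locally uniformly for small $\tau$. They are therefore uniformly Lipschitz near $v$. Hence $U_\Omega-U_S\to0$, and since $U_S=P_S$,
$$E(\Omega)=\lim P_\Omega\ge\lim U_\Omega=\lim P_S=E(S).$$
This proves (1) in $\R^n$.

Under the hypothesis of (3) we may take $S$ with $s=\sigma$. If $\Omega$ is a minimizer, then $P_\Omega-U_\Omega\to0$, and $\Omega$ is standard in $\Sn$ by Proposition \ref{compare}. Each fluid of such a cluster has positive density at every point of its closure, since the spheres bounding it there have independent normals. The bubbles have finite Euclidean volume, so the point at infinity is interior to the exterior fluid. Thus $\Omega$ is standard in $\R^n$.
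\end{proof}

\end{document}
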